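# Local experiments determine a solution of the Einstein equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that small experiments near a freely falling observer determine a globally hyperbolic solution of the Einstein–scalar field equations, up to diffeomorphism, wherever signals can go and return. Both the metric and the scalar fields are recovered. There is no nondegeneracy assumption, and the number of scalar fields may be zero, so the theorem includes pure gravity. We also characterize linearization stability for localized sources.

## 1. Introduction

Kurylev, Lassas and Uhlmann [1] ask whether an observer can determine the surrounding spacetime by active measurements. A basic difficulty is that sources must obey a conservation law that depends on the solution. They construct enough sources under their Condition A, which requires five suitably independent scalar fields throughout the laboratory.

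The best later results known to me are the following. All references are from memory.

- Kurylev, Lassas, Oksanen and Uhlmann [2] recover the conformal class of a causal diamond. They assume at least four scalar fields whose differentials span the cotangent space in the laboratory.
- Uhlmann and Wang [3] recover the metric under a microlocal linearization stability hypothesis, with applications to scalar and electromagnetic fields.
- Lassas, Uhlmann and Wang [4] recover vacuum backgrounds by adding a Maxwell field and using electromagnetic sources.

We remove these hypotheses and auxiliary fields. We also recover the scalar fields, which to my knowledge is new even under Condition A.

### The equations

Fix $L\ge0$ and $V\in C^\infty(\mathbb R^L)$. A *field* $\Phi=(g,\phi)$ on a 4-manifold consists of a Lorentzian metric and a map to $\mathbb R^L$. Put
$$T_{ab}=\partial_a\phi\cdot\partial_b\phi-\big(\tfrac12|d\phi|^2+V(\phi)\big)g_{ab},$$
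$$\mathcal E(\Phi)=\big((\mathrm{Ein}(g)-T)^\sharp,\ -2(\Box_g\phi-V'(\phi))\big)\,d\mathrm{vol}_g .$$
The equations of [1] are $\mathcal E(\Phi)=F$, with the source written as a density $F=(F^{ab},F_\ell)$. For $L=0$ they describe pure gravity with cosmological constant $V$.

Sources pair with perturbations $u=(h,\psi)$ by $\langle F,u\rangle=\int F^{ab}h_{ab}+F_\ell\psi_\ell$. The Bianchi identity forces
$$(\operatorname{Div}_\Phi F)^b:=\partial_aF^{ab}+\Gamma^b_{ac}F^{ac}-\tfrac12F_\ell\nabla^b\phi_\ell=0. \tag{1}$$
Equivalently, $\langle F,\mathcal L_Y\Phi\rangle=0$ for all compactly supported vector fields $Y$.

A *background* is a smooth globally hyperbolic solution $(M,\hat\Phi)$ of $\mathcal E(\hat\Phi)=0$, with a Cauchy temporal function $\mathbf t$. Write $\operatorname{Div}=\operatorname{Div}_{\hat\Phi}$, and call $f$ *conserved* if $\operatorname{Div}f=0$. A *symmetry* on an open set is a vector field $Y$ with $\mathcal L_Y\hat\Phi=0$ there.

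### The measurements

Let $Z\subset\mathbb R^3$ be an open ball. A *laboratory* is an embedding $\hat X:[-1,1]\times\bar Z\to M$ whose curves $t\mapsto\hat X(t,z)$, the *observers*, are future timelike geodesics. We require $\mathbf t<0$ at $t=-1$, $\mathbf t>0$ for $t\ge0$, and $\mathbf t=1$ at $t=1$. Every sufficiently thin tube with spacelike top satisfies this for a suitable $\mathbf t$ [5]. Set
$$U=\hat X((-1,1)\times Z),\qquad U^+=\hat X((0,1)\times Z),\qquad D=I^+(U^+)\cap I^-(U).$$
The set $D$ is connected and contains every diamond $I^+(p^-)\cap I^-(p^+)$ with $p^\pm\in U^+$.

For a perturbed metric $g$, let $X_g(\cdot,z)$ be the $g$-geodesic with the same initial data at $t=-1$. An *experiment* is a smooth field $\Phi$ on $\{\mathbf t\le1\}$ such that

- $\Phi-\hat\Phi$ has compact support in $\{0<\mathbf t\le1\}$;
- the source $\mathcal E(\Phi)$ is supported in $X_g(\{t>0,\ z\in Z\})$.

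Its *record* is $\operatorname{Rec}\Phi=X_g^*\Phi$, the field in the observers' own coordinates. The record is invariant under diffeomorphisms that fix $\{\mathbf t\le0\}$ pointwise. Convergence of experiments means $C^\infty$ convergence with $\Phi-\hat\Phi$ supported in a fixed compact set.

Two backgrounds with laboratories, and with the same $L$ and $V$, have *the same response* if the following holds. For every sequence of experiments converging to either background, there is a sequence converging to the other whose records eventually agree with those of the first, wherever both are defined.

**Theorem 1.** *If $(M,\hat\Phi)$ and $(M',\hat\Phi')$ have the same response, there is a diffeomorphism $\Psi:D\to D'$, equal to $\hat X'\circ\hat X^{-1}$ on $U^+$, such that*
$$\Psi^*\hat g'=\hat g,\qquad \Psi^*\hat\phi'=\hat\phi .$$
*If $U^+$ has no nonzero symmetry, it suffices to test sequences whose sources lie in a fixed compact subset of $U^+$.*

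This covers Minkowski space, de Sitter space, the Kerr exterior and single-field cosmologies. Conjugate points and cut points are allowed.

Call $\Omega$ a *convex patch* if it is a bounded convex open set in a chart that contains its closure.

**Theorem 2.** *(i) Every conserved $f\in C_c^\infty(U^+)$ equals $\partial_\varepsilon\mathcal E(\Phi_\varepsilon)|_{\varepsilon=0}$ for a smooth family of experiments with $\Phi_0=\hat\Phi$.*

*(ii) For a convex patch with $\bar\Omega\subset\{0<\mathbf t<1\}$, the following are equivalent.*

- *Every conserved $f\in C_c^\infty(\Omega)$ equals $\partial_\varepsilon\mathcal E(\Phi_\varepsilon)|_{\varepsilon=0}$ for a smooth family on $\{\mathbf t\le1\}$ that equals $\hat\Phi$ when $\varepsilon=0$ or $\mathbf t\le0$ and has sources supported in $\bar\Omega$.*
- *$\Omega$ has no nonzero symmetry.*

Condition A excludes symmetries. Part (ii) explains why, on symmetric backgrounds, we let sources remain on until the measurement ends: the laboratory has to absorb the recoil. As in the main theorem of [1], no energy condition is imposed on the controlled sources.

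**Borrowed ideas.** Higher-order linearization and light observation sets come from [6]. Three-wave interactions and their Gaussian beam version come from [7, 8]. Reading the conformal factor from an amplitude follows [3]. Theorem 2(ii) is a local analogue of the Fischer–Marsden–Moncrief theorem. Bogovskii-type operators have been used in relativity by Mao, Oh and Tao, and results like Lemma 3 appear in work of Delay and of Isett–Mao–Oh–Tao. Our linear gauge appears in work of Hack. Lemma 7(ii) computes a component of DeWitt's four-graviton amplitude.

## 2. The reduced equation

Define
$$H^c=g^{ab}(\Gamma^c_{ab}-\hat\Gamma^c_{ab})-2(\phi-\hat\phi)\cdot\hat\nabla^c\hat\phi,$$
$$\mathcal R(\Phi)=\mathcal E(\Phi)-\big(\nabla^{(a}H^{b)}-\tfrac12g^{ab}\nabla_cH^c,\ 2H(\phi)\big)d\mathrm{vol}_g .$$
Then $\mathcal R(\Phi)=F$ is a quasilinear wave system, and
$$\operatorname{Div}_\Phi\mathcal R(\Phi)=-\tfrac12Q_\Phi H\,d\mathrm{vol}_g,\qquad Q_\Phi H=\Box_gH+\mathrm{Ric}(H)-2H(\phi)\cdot\nabla\phi. \tag{2}$$

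We use three standard consequences of energy estimates [9]. Sobolev spaces are spacetime spaces, and $s_0$ is a fixed large integer.

**(W1)** Fix a slab $\{\mathbf t\le b\}$ and a compact subset of $\{\mathbf t>0\}$. For $F$ supported in that set and small in $H^{s_0}$, the equation $\mathcal R(\Phi)=F$ has a unique solution $\operatorname{Sol}F$ near $\hat\Phi$ that equals $\hat\Phi$ in the past. It equals $\hat\Phi$ outside $J^+(\operatorname{supp}F)$.

For $s\ge s_0$, Sol maps $H^s$-bounded sets to $H^{s+1}$-bounded sets. It is Lipschitz $H^{s_0}\to H^{s_0}$, Lipschitz $H^s\to H^{s+1}$ on $C^\infty$-bounded sets, and smooth $C^\infty\to C^\infty$.

**(W2)** If $\Phi=\operatorname{Sol}F$ satisfies (1) on $\{\mathbf t\le1\}$, then $H=0$ there by (2). Hence $\mathcal E(\Phi)=F$ there.

**(W3)** Suppose experiments $\Phi_n$ converge to $\hat\Phi$, and let $b<1$. After applying diffeomorphisms that tend to the identity and fix the past, we have $H=0$ on $\{\mathbf t\le b\}$. These diffeomorphisms solve the forced wave map equation $\Box_{g_n,\hat g}\kappa=-2(\phi_n-\hat\phi\circ\kappa)\cdot(\hat\nabla\hat\phi)\circ\kappa$.

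From now on, linear operations use $\hat g$. Write $\bar h=h-\frac12(\operatorname{tr}h)\hat g$. The linearization of $H$ is
$$Cu=\operatorname{div}\bar h-2\psi\cdot\nabla\hat\phi .$$
The linearizations $P$ of $\mathcal R$ and $\dot{\mathcal E}$ of $\mathcal E$ satisfy
$$\langle Pu,v\rangle=\langle\dot{\mathcal E}u,v\rangle+\int\hat g(Cu,Cv)\,d\mathrm{vol}.$$
Since $-\mathcal E$ is the Euler–Lagrange expression of $\int(R-|d\phi|^2-2V)\,d\mathrm{vol}$, the operator $P$ is symmetric.

The only first-order terms of $\dot{\mathcal E}$ are $-2\nabla^{(a}\psi\cdot\nabla^{b)}\hat\phi+\hat g^{ab}\nabla^c\psi\cdot\nabla_c\hat\phi$ and $2(\operatorname{div}\bar h)(\hat\phi)$. The gauge term cancels both. Thus
$$Pu=J(\Box u+Wu),\qquad J(h,\psi)=(-\tfrac12\bar h^\sharp,-2\psi)\,d\mathrm{vol}, \tag{3}$$
where $W$ has order zero. With $Q=Q_{\hat\Phi}$ we also have
$$\operatorname{Div}Pu=-\tfrac12QCu\,d\mathrm{vol},\qquad C\mathcal L_Y\hat\Phi=QY. \tag{4}$$
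Let $G$ be the retarded inverse of $P$.

Finally, write $\mathcal R(\hat\Phi+u)$ using $\hat g$-covariant derivatives. Its formula shows the following.

**(S)** Each term contains at most two derivatives of $u$ in total. Terms with two derivatives involve the background only through the pointwise value of $\hat g$. Terms with one derivative involve only $\hat g$ and $d\hat\phi$, and are linear in $d\hat\phi$.

## 3. Exact solutions with a prescribed linear source

Let $\Omega$ be a convex patch, and let $H^s_\Omega$ denote the $H^s$ sections supported in $\bar\Omega$. By Killing transport along segments, the symmetries of $\Omega$ form a finite-dimensional space, are smooth up to the boundary, and are determined by their restriction to any nonempty open $O\subset\Omega$.

Fix such an $O$ and a basis $Y_\alpha$ of the symmetries. Choose dual vector densities $w_\alpha\in C_c^\infty(O)$, and put $\Pi w=\sum_\alpha w_\alpha\int\hat g(w,Y_\alpha)$.

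**Lemma 3.** *There is a linear operator $B$, bounded $H^s_\Omega\to H^{s+1}_\Omega$ for every integer $s\ge0$, with $\operatorname{Div}B=I-\Pi$.*

*Proof.* Bogovskii's operator $\mathfrak B$ has these mapping properties and satisfies $\partial_a(\mathfrak Bw)^a=w-\vartheta\int w$ for a fixed $\vartheta\in C_c^\infty(\Omega)$ [10]. Following Belinfante, put
$$A^{ab}=(\mathfrak Bw^b)^a,\qquad N^{cab}=(\mathfrak B(A^{ab}-A^{ba}))^c,\qquad K^{cab}=\tfrac12(N^{cab}+N^{abc}-N^{bca}).$$
Then $K^{cab}=-K^{acb}$ and $K^{cab}-K^{cba}=N^{cab}$. Up to smoothing terms of finite rank, $A^{ab}-\partial_cK^{cab}$ is therefore symmetric and has coordinate divergence $w^b$. Let $B_0w$ be its symmetric part, with zero scalar components. Both $B_0$ and $\operatorname{Div}B_0-I$ gain one derivative.

Let $\mathcal W=\ker\Pi\subset L^2(\Omega)$. Integration by parts gives $\operatorname{Div}H^1_\Omega\subset\mathcal W$. Moreover, $\operatorname{Div}C_c^\infty(\Omega)$ is dense in $\mathcal W$. Indeed, an $L^2$ vector field annihilating it is a weak symmetry, and it is smooth because Killing's operator is overdetermined elliptic.

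The operator $\operatorname{Div}B_0$ is Fredholm of index zero on $\mathcal W$. By density, its range has a complement inside $\operatorname{Div}C_c^\infty(\Omega)$. Adding to $B_0$ a finite-rank operator with values in $C_c^\infty(\Omega)$, we obtain $B_1$ with $\operatorname{Div}B_1$ invertible on $\mathcal W$. Since $\operatorname{Div}B_1-I$ gains a derivative, the inverse is bounded on every $\mathcal W\cap H^s_\Omega$. Take $B=B_1(\operatorname{Div}B_1)^{-1}(I-\Pi)$. ∎

Suppose $\bar\Omega\subset\{0<\mathbf t<b\}$. Let $f_\varepsilon=\sum_j\varepsilon_jf_j$ be a finite combination of conserved sources in $C_c^\infty(\Omega)$.

**Proposition 4.** *For small $\varepsilon$, the equation*
$$F=f_\varepsilon-\mathcal N(F),\qquad \mathcal N(F)=B\big[(\operatorname{Div}_{\operatorname{Sol}F}-\operatorname{Div})F\big], \tag{5}$$
*has a smooth solution $F(\varepsilon)=f_\varepsilon+O(|\varepsilon|^2)$, supported in $\bar\Omega$ and smooth in $\varepsilon$. It satisfies $\operatorname{Div}_{\operatorname{Sol}F}F\in\operatorname{ran}\Pi$.*

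*Proof.* By (1), $\operatorname{Div}_{\hat\Phi+u}-\operatorname{Div}$ is multiplication by a smooth function of $(x,u,\partial u)$ that vanishes when $(u,\partial u)=0$. It does not differentiate $F$. By (W1), $\mathcal N$ therefore gains one derivative, and in $H^{s_0}$
$$\|\mathcal N(F)-\mathcal N(\tilde F)\|\lesssim(\|F\|+\|\tilde F\|)\|F-\tilde F\|.$$
The contraction principle solves (5), with Lipschitz dependence on $\varepsilon$.

Induction on $s$ shows that $F(\varepsilon)$ is bounded, and then Lipschitz in $\varepsilon$, in every $H^s$. The derivative $d\mathcal N(F)$ is small on $H^{s_0}$ and gains a derivative, so $I+d\mathcal N(F)$ is uniformly invertible on each $H^s_\Omega$ with $s\geq s_0$. Difference quotients thus converge to $\partial_jF=(I+d\mathcal N(F))^{-1}f_j$. Repeating this gives all higher derivatives.

Applying Div to (5) yields $\operatorname{Div}_{\operatorname{Sol}F}F=\Pi(\operatorname{Div}_{\operatorname{Sol}F}-\operatorname{Div})F$. ∎

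If $\Omega$ has no nonzero symmetry, then $\Pi=0$, and (W2) gives the existence half of Theorem 2(ii).

For Theorem 2(i), extend the observers slightly beyond $t=1$. Take $\Omega=(a,1+\delta)\times Z_1$ containing the supports, with $a>0$ and a ball $Z_1\Subset Z$. Put $O=\Omega\cap\{t>1\}$. The defect in the conservation law then lies in $\{\mathbf t>1\}$, so $\operatorname{Sol}F(\varepsilon)$ restricts to an experiment by (W2).

If $U^+$ has no nonzero symmetry, we may instead take a large cylinder $\Omega\Subset U^+$. Indeed, along an exhaustion the spaces of symmetries restrict injectively and so stabilize, necessarily at zero. Only these experiments and the trivial one are used below, which accounts for the last sentence of Theorem 1.

## 4. A trilinear identity

Suppose the two backgrounds have the same response. The trivial experiment gives $\hat X^*\hat\Phi=\hat X'^*\hat\Phi'$. We identify both laboratories with the coordinate cylinder. Two subsets of $U$ are *unrelated* if they are causally unrelated in both spacetimes.

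**Proposition 5.** *Let $f_1,f_2,f_3\in C_c^\infty(U^+)$ be conserved, with mutually unrelated supports. Then, on $U$,*
$$\partial_{\varepsilon_1}\partial_{\varepsilon_2}\partial_{\varepsilon_3}\big|_0\operatorname{Rec}\operatorname{Sol}f_\varepsilon=\partial_{\varepsilon_1}\partial_{\varepsilon_2}\partial_{\varepsilon_3}\big|_0\operatorname{Rec}\operatorname{Sol}'f_\varepsilon. \tag{6}$$

This needs proof because $\operatorname{Sol}f_\varepsilon$ need not be an experiment, and the two gauges need not agree in $U$.

*Proof.* For smooth families, write $\equiv$ for equality of the derivatives $\partial_\varepsilon^\beta|_0$ with $\beta\in\{0,1\}^3$. Smooth maps preserve this relation.

When $\varepsilon_k=0$, the field $\Phi=\operatorname{Sol}f_\varepsilon$ equals $\hat\Phi$ near $J^-(\operatorname{supp}f_k)$. So the observers are also unperturbed near $\operatorname{supp}f_k$. Since terms divisible by $\varepsilon_k^2$ are $\equiv0$, we obtain, in either spacetime,
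$$(\operatorname{Div}_\Phi-\operatorname{Div})f_\varepsilon\equiv0,\qquad X_g^*f_\varepsilon\equiv f_\varepsilon,\qquad (X_g)_*f_\varepsilon\equiv f_\varepsilon. \tag{7}$$

Take the experiments $\operatorname{Sol}F(\varepsilon)$ of Section 3. We have $\mathcal N(f_\varepsilon)\equiv0$ and $d\mathcal N(0)=0$, so induction on $|\beta|$ in (5) gives $F(\varepsilon)\equiv f_\varepsilon$. Hence the recorded source
$$F^{\rm lab}(\varepsilon)=\mathcal E(\operatorname{Rec}\operatorname{Sol}F(\varepsilon))=X_{g(\varepsilon)}^*F(\varepsilon)$$
also satisfies $F^{\rm lab}(\varepsilon)\equiv f_\varepsilon$.

Let $\varepsilon^n\to0$, and take experiments on $M'$ with the same records. By (W3), on any slab $\{\mathbf t'\le b\}$ with $b<1$ we may write them as $\operatorname{Sol}'F_n'$, with $F_n'\to0$ in $C^\infty$. Equality of records gives
$$F'_n=\mathcal T(\varepsilon^n,F'_n),\qquad \mathcal T(\varepsilon,F)=(X_{\operatorname{Sol}'F})_*F^{\rm lab}(\varepsilon).$$
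Now $F^{\rm lab}(0)=0$. By (W1) and smooth dependence of geodesics on the metric, for each $k$ and $b_1<b$ there is $k_1$ such that
$$\|\mathcal T(\varepsilon,F)-\mathcal T(\varepsilon,\tilde F)\|_{C^k(\mathbf t'\le b_1)}\lesssim|\varepsilon|\,\|F-\tilde F\|_{C^{k_1}(\mathbf t'\le b)}$$
for small $F,\tilde F$ in a $C^\infty$-bounded set.

Define smooth families $F^{[0]}=f_\varepsilon$ and $F^{[m+1]}=\mathcal T(\varepsilon,F^{[m]})$. By (7), each is $\equiv f_\varepsilon$. Four applications of the estimate give
$$F'_n-F^{[4]}(\varepsilon^n)=O(|\varepsilon^n|^4)$$
in every $C^k$ on every slab below $\mathbf t'=1$.

Thus $\operatorname{Rec}\operatorname{Sol}F(\varepsilon)$ and $\operatorname{Rec}\operatorname{Sol}'F^{[4]}(\varepsilon)$ differ by $O(|\varepsilon|^4)$ along every sequence, locally in $U$. Their cubic Taylor polynomials coincide, which proves (6). ∎

By trilinearity, (6) extends to complex sources.

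## 5. Gaussian beams with conserved sources

Write $\approx$ when a difference is *negligible*, meaning $O(\tau^{-N})$ locally in every $C^k$, for every $N$, as $\tau\to\infty$.

Let $\gamma$ be a compact null geodesic segment crossing the slab. Let $\xi\ne0$ be a parallel covector along it with $k=\xi^\sharp$ tangent to $\gamma$, of either time orientation. The Gaussian beam construction [11] gives a phase $S$ such that

- $S=0$ and $dS=\xi$ on $\gamma$;
- $\operatorname{Im}S\gtrsim\operatorname{dist}(\cdot,\gamma)^2$;
- $\hat g(dS,dS)$ vanishes to infinite order on $\gamma$.

It also gives amplitudes solving
$$(2\nabla_{\nabla S}+\Box S)A_m=i(\Box+W)A_{m-1},\qquad A_{-1}=0, \tag{8}$$
to infinite order on $\gamma$. The jets along $\gamma$ are uniquely determined by the jets at one point within a transversal hypersurface. For $A_m$ these initial jets are arbitrary. With $A\sim\sum\tau^{-m}A_m$ supported in a thin tube, $u=e^{i\tau S}A$ satisfies $Pu\approx0$. The construction is valid through conjugate points.

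**Lemma 6.** *Let $\mathbf a=(a,c)$ be parallel along $\gamma$, with $\bar a(k,\cdot)=0$. Let $2k\alpha+(\Box S)\alpha=0$ on $\gamma$. Then there is a beam with $A_0=\alpha\mathbf a$ on $\gamma$ and $Cu\approx0$.*

*Given $x\in\gamma$, the beam can be switched on just after $x$, or off just before $x$, so that the resulting $\tilde u=e^{i\tau S}\tilde A$ satisfies $P\tilde u\approx f$. Here $f$ is exactly conserved, supported arbitrarily near $x$, and constructed using only the background near $x$.*

*Proof.* Write $A_m=(h_m,\psi_m)$. Then $Cu\sim e^{i\tau S}\sum\tau^{1-m}\Gamma_m$, where
$$\Gamma_m=i\bar h_m(\nabla S,\cdot)+CA_{m-1}. \tag{9}$$
The map $h\mapsto\bar h(\nabla S,\cdot)$ is onto. We can therefore choose the initial jets of the $A_m$ successively so that those of the $\Gamma_m$ vanish. By (4), the $\Gamma_m$ solve the transport equations for $Q$. Hence they vanish to infinite order along $\gamma$, and $Cu\approx0$.

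Let $\chi$ be a monotone cutoff performing the switch. By the same surjectivity, we solve $Cw\approx-[C,\chi]u$ algebraically, order by order, with $w=e^{i\tau S}O(\tau^{-1})$ supported in the switching region. Put
$$\tilde u=\chi u+w,\qquad \tilde f=[P,\chi]u+Pw.$$
Then $C\tilde u\approx0$ and $P\tilde u\approx\tilde f$, so $\operatorname{Div}\tilde f\approx0$ by (4).

Apply Lemma 3 on a small ball containing $\operatorname{supp}\tilde f$. Since $\Pi\operatorname{Div}\tilde f=0$, the source $f=\tilde f-B\operatorname{Div}\tilde f$ is conserved, and $f\approx\tilde f$. ∎

For a beam that is switched on, $Gf\approx\tilde u$. We call a beam *gravitational* if $c=0$ and $\bar a=n\otimes n$, with $n$ a parallel unit covector orthogonal to $\xi$. We call it *scalar* if $a=0$.

### End of the proof of Theorem 2

Suppose $Y\ne0$ is a symmetry of $\Omega$, and extend it smoothly with compact support. If $f$ is realized by a family as in Theorem 2(ii), then $\langle\mathcal E(\Phi_\varepsilon),\mathcal L_Y\Phi_\varepsilon\rangle=0$. The coefficient of $\varepsilon^2$ gives $\langle f,\mathcal L_Y\dot\Phi\rangle=0$.

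Solve $QY_1=C\dot\Phi$ with zero past data. By (4), $\dot\Phi=Gf+\mathcal L_{Y_1}\hat\Phi$. In $\Omega$ we have $\mathcal L_Y\mathcal L_{Y_1}\hat\Phi=\mathcal L_{[Y,Y_1]}\hat\Phi$, which $f$ annihilates. Thus $\langle f,\mathcal L_YGf\rangle=0$.

If every conserved $f$ were realized, polarization would give
$$\langle f_0,\mathcal L_YGf_1\rangle+\langle f_1,\mathcal L_YGf_0\rangle=0$$
for all complex conserved $f_0,f_1\in C_c^\infty(\Omega)$.

Take a gravitational beam $u$ along a short null segment in $\Omega$ with $\xi(Y)\ne0$. Let $f_1$ switch it on, and let $f_0$ switch off its complex conjugate $u^*$ at a later time. The second term vanishes by causality. Since $\mathcal L_Y$ commutes with $P$ in $\Omega$, the first term is, up to a negligible error,
$$\langle[P,\chi]u^*,\mathcal L_Yu\rangle=-\tfrac12\tau^2\xi(Y)\int e^{-2\tau\operatorname{Im}S}(k\chi)|\alpha|^2\,d\mathrm{vol}\,(1+o(1)).$$
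Here $k$ and $\alpha$ are extended smoothly off the ray. As $k\chi$ has one sign, this has exact order $\tau^{1/2}$, a contradiction. ∎

## 6. Interaction of three waves

### The flat calculation

In Minkowski space $(\mathbb R^4,\eta)$, let $\xi_0,\dots,\xi_3$ be pairwise independent real null covectors with sum zero. They span a Lorentzian 3-plane. Let $n$ be its unit normal. For $\{i,j,k\}=\{1,2,3\}$, put
$$\lambda_i=\frac{(\xi_i\cdot\xi_j)(\xi_i\cdot\xi_k)}{\xi_j\cdot\xi_k},\qquad\lambda=\lambda_1+\lambda_2+\lambda_3.$$
Each $\lambda_i$ has the sign of $(\xi_1\cdot\xi_2)(\xi_2\cdot\xi_3)(\xi_1\cdot\xi_3)$. Therefore
$$\lambda\ne0,\qquad 0<\lambda_i/\lambda<1. \tag{10}$$

Use formal parameters with $\varepsilon_j^2=\nu^2=0$, and put $e_j=\varepsilon_je^{i\xi_j\cdot x}$. Take $V=0$ and the background $(\eta,\nu\,p\cdot x)$, where $p$ is a constant $\mathbb R^L$-valued covector. Given constant amplitudes $\mathbf a_1,\mathbf a_2,\mathbf a_3$, consider
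$$\Phi=\hat\Phi+\sum_j\mathbf a_je_j+\sum_{j<k}\mathbf a_{jk}e_je_k+\mathbf a_{123}e_1e_2e_3 .$$
Here $P=J\Box$, and $\xi_j+\xi_k$ is not null. So there is a unique choice of the $\mathbf a_{jk}$ for which
$$\mathcal R(\Phi)=\mathbf r\,e_1e_2e_3\,dx .$$
The coefficient $\mathbf r$ is trilinear in the $\mathbf a_j$. It is independent of $\mathbf a_{123}$ because $\xi_0$ is null.

**Lemma 7.** *(i) If $\mathbf a_j=(a_j,\nu d_j)$ with $\bar a_j=4n\otimes n$ for $j=1,2,3$, then*
$$\mathbf r=8\Big(\lambda\,n\otimes n,\ \nu\sum_j\lambda_jd_j\Big).$$

*(ii) Let $\nu=0$. For $j=0,\dots,3$, let $\mathbf a_j=(a_j,0)$ with $\bar a_j=\alpha_jn_j\otimes n_j$ and $n_j\in n+\mathbb R\xi_j$. Then*
$$\mathbf r\cdot\mathbf a_0=\tfrac1{16}\lambda\,\alpha_0\alpha_1\alpha_2\alpha_3 .$$

*Proof.* (i) Write $\eta=\eta_3+dy^2$ with $n=dy$. Consider $g=e^{-2\sigma}m+e^{2\sigma}dy^2$, where the 3-metric $m$ and the function $\sigma$ are independent of $y$. The warped product formulas give
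$$\mathrm{Ric}(g)=\mathrm{Ric}(m)-2\,d\sigma\otimes d\sigma+(\Box_m\sigma)(m-e^{4\sigma}dy^2).$$
Also $\Box_gy=0$, and $\Box_g=e^{2\sigma}\Box_m$ on functions independent of $y$. Choose
$$\sigma=\sum e_j,\qquad m=\eta_3+\sum_{j<k}m_{jk}e_je_k,\qquad m_{jk}=-2\,\frac{\xi_j\otimes\xi_k+\xi_k\otimes\xi_j}{\xi_j\cdot\xi_k},$$
and $\phi=\nu(p\cdot x+\sum d_je_j)$. This field has the prescribed linear terms.

Products of two quadratic monomials in the $e_j$ vanish, so linearized formulas are exact for $m$. We have $\operatorname{tr}m_{jk}=-4$ and $m_{jk}(\xi_j+\xi_k,\cdot)=-2(\xi_j+\xi_k)$. Thus the coordinates are harmonic for $m$, and hence for $g$. Since $\nu^2=0$, we get $H=0$ and $T=0$. Furthermore,
$$\mathrm{Ric}(m)=\sum_{j<k}(\xi_j\cdot\xi_k)m_{jk}e_je_k=2\,d\sigma\otimes d\sigma,$$
$$\Box_me_i=m_{jk}(\xi_i,\xi_i)\,e_1e_2e_3=-4\lambda_i\,e_1e_2e_3 .$$
It follows that $\mathrm{Ric}(g)=4\lambda(2n\otimes n-\eta)e_1e_2e_3$, so $\mathrm{Ein}(g)=8\lambda\,n\otimes n\,e_1e_2e_3$. Likewise $-2\Box_g\phi=8\nu\sum\lambda_jd_j\,e_1e_2e_3$. This proves (i).

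(ii) By trilinearity, assume $\alpha_1=\alpha_2=\alpha_3=4$. Start with the metric above. For nonempty $I\subset\{1,2,3\}$, put $e_I=\prod_{j\in I}e_j$ and $\xi_I=\sum_{j\in I}\xi_j$. For a constant vector $\zeta$, the formal diffeomorphism $g\mapsto g+\mathcal L_{\zeta e_I}g$ leaves $\mathrm{Ein}(g)$ unchanged, because $e_Ie_1e_2e_3=0$. It changes $a_I$ by $i(\xi_I\otimes\zeta+\zeta\otimes\xi_I)$, and otherwise changes only coefficients of higher degree.

With $I=\{j\}$ we obtain the prescribed $a_j$. With $I=\{j,k\}$, the coefficient of $e_I$ in $H$ changes by $-(\xi_I\cdot\xi_I)\zeta$, so we can make it vanish. The resulting metric solves the reduced equation through degree two.

In degree three, the gauge term is the trace reversal of a symmetrized product with $\xi_0$. It pairs to zero with $a_0$, since $\bar a_0(\xi_0,\cdot)=0$. Hence $\mathbf r\cdot\mathbf a_0=8\lambda\,a_0(n,n)=4\lambda\alpha_0$. ∎

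### The measured quantity

A *configuration* consists of null directions at mutually unrelated points $x_1,x_2,x_3\in U^+$ and at a point $x_0\in U$. In each spacetime it determines future rays $\gamma_1,\gamma_2,\gamma_3$, followed to the top of the slab, and a past ray $\gamma_0$. We require that, within $U$, the observer through $x_0$ misses $\gamma_1,\gamma_2,\gamma_3$ in both spacetimes.

The configuration *focuses at* $q\in M$ if

- $q$ is the only common point of the four rays in $M$, and is none of the $x_j$;
- the four directions at $q$ are distinct and linearly dependent.

Any three distinct null directions are independent. So in this case we can, and do, scale the covectors so that $\sum\xi_j=0$ at $q$, with all $\xi_j\neq0$.

Let $f_1,f_2,f_3$ switch beams on at $x_1,x_2,x_3$, and let $f_0$ switch a beam off at $x_0$. Use the same sources, with sufficiently small supports, in both spacetimes. Let $u_j,u_{jk},u_{123}$ be the mixed derivatives of $\operatorname{Sol}f_\varepsilon$ at $\varepsilon=0$. Define
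$$\mathcal I(\tau)=\langle f_0,u_{123}\rangle,$$
and define $\mathcal I'$ in the same way on $M'$.

**Proposition 8.** *(a) $\mathcal I\approx\mathcal I'$.*

*(b) If the four rays have no common point in $M$, then $\mathcal I\approx0$.*

*(c) If the configuration focuses at $q$, put $S=\sum S_j$ and $\mathbf a_j=A_{j,0}(q)$. Then*
$$\lim_{\tau\to\infty}\mathcal I=-(\mathbf r\cdot\mathbf a_0)\int_{T_qM}e^{iS''(q)(y,y)/2}\,d\mathrm{vol}_q(y), \tag{11}$$
*where $\mathbf r$ is computed in $T_qM$ with $\nu=0$. The Gaussian integral is nonzero.*

*Proof.* All quantities grow at most polynomially in $\tau$. Let $P_2,P_3$ be the second and third derivatives of $\mathcal R$ at $\hat\Phi$. Then $u_j\approx\tilde u_j$ and
$$Pu_{jk}=-P_2(u_j,u_k),\qquad Pu_{123}=-P_3(u_1,u_2,u_3)-\sum_{\rm cyc}P_2(u_i,u_{jk}).$$

Since $x_j$ and $x_k$ are unrelated, $\gamma_j$ and $\gamma_k$ lie on different geodesics and meet in finitely many points. Away from those points, $P_2(u_j,u_k)$ is negligible. At those points, $d(S_j+S_k)$ is not null. Solving algebraically order by order, and applying $G$ to the negligible error, gives
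$$u_{jk}\approx e^{i\tau(S_j+S_k)}A_{jk}.$$
The amplitude has an expansion in $\tau^0,\tau^{-1},\dots$ and is supported near $\gamma_j\cap\gamma_k$.

In particular, $u_j$ and $u_{jk}$ are negligible near the observer through $x_0$. So are the corresponding $\varepsilon$-derivatives of $X_g$, which solve linear ODEs with negligible forcing and zero initial data. By the chain rule, the left side of (6) is $\approx u_{123}+\mathcal L_Y\hat\Phi$ near $x_0$, for some vector field $Y$. The same holds in $M'$. Pairing with the conserved source $f_0$ removes the Lie derivatives and proves (a).

The symmetry of $P$ gives $\mathcal I\approx\langle Pu_{123},\tilde u_0\rangle$. There are no boundary terms, since $u_{123}$ vanishes in the past and $\tilde u_0$ vanishes in the future. The integrand is negligible away from common points of the four rays, which proves (b).

In case (c) we obtain
$$\mathcal I\sim-\tau^2\int e^{i\tau S}(\mathcal A_0+\tau^{-1}\mathcal A_1+\cdots)\,d\mathrm{vol}, \tag{12}$$
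with amplitudes supported near $q$. Only terms with two derivatives on the exponentials contribute to $\mathcal A_0$ and to the leading part of $A_{jk}$. By (S), $\mathcal A_0(q)=\mathbf r\cdot\mathbf a_0$.

Finally, $S(q)=0$, $dS(q)=0$, and $\operatorname{Im}S''(q)$ is positive definite. Rescaling by $\tau^{-1/2}$ and using dominated convergence gives (11). ∎

Choose gravitational beams with a common polarization $n$ at $q$. Then (10), Lemma 7(ii) and Proposition 8 imply:

**(F)** *If a configuration focuses in one spacetime, its four rays have a common point in the other.*

## 7. Proof of Theorem 1

### Causal preliminaries

We use the following standard facts about globally hyperbolic spacetimes [12].

- The causal relation is closed, and strong causality holds.
- A causal curve that is not a null pregeodesic has chronologically related endpoints.
- Strictly before the cut point of a null ray, there is no conjugate point and no second connecting causal geodesic.
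- The cut parameter is positive and lower semicontinuous.

By strong causality, distinct points on one level set of $\mathbf t$ that are close enough to a given point of $U$ are unrelated.

For $\mathbf t(q)>0$, let $\rho(q,z)$ be the first time at which observer $z$ meets $J^+(q)$, with $\rho=1$ if there is none. This function is continuous, because the chronological relation is open and the causal relation is closed. Its graph over $\{\rho<1\}$ is
$$E(q)=U\cap\partial J^+(q),$$
which is nonempty for $q\in D$.

Call $x\in E(q)\setminus\{q\}$ *regular* if it strictly precedes the cut point on a ray from $q$. Regular points form an open subset of $E(q)$. They are dense, as one sees by sliding points backward along their rays.

At a regular point the exponential map is a local diffeomorphism, and the observer is transverse to the light cone. So $\rho$ is smooth there, and by first variation $d_q\rho$ is a nonzero multiple of the ray's covector at $q$. An open set of regular points corresponds to an open set of null directions at $q$.

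**A nonempty $E(q)$ determines $q$.** Suppose $E(q)=E(\tilde q)$ with $q\ne\tilde q$. Near a point regular for both, the null generators of this hypersurface extend backward through both points. Say $q$ is the earlier one. Two different generators give two null geodesics from $q$ to $\tilde q$. Their continuations beyond $\tilde q$ then lie in $I^+(q)$, a contradiction.

The null directions at $q$ form a sphere. Four of them are linearly dependent exactly when they lie on a circle.

**Lemma 9.** *Let three rays from mutually unrelated points of $U^+$ pass through $q\in D$, with directions $\theta_1,\theta_2,\theta_3$. Suppose $\gamma_1$ and $\gamma_2$ first meet at $q$. Let $x\in E(q)$ be regular, and suppose its direction is a fourth point of the circle through the $\theta_j$. Then there are regular points $x_0$ arbitrarily near $x$, with direction on that circle, that complete a configuration focusing at $q$.*

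*Proof.* Vary the direction along the circle and the endpoint along the ray. This sweeps out a surface in $E(q)$, which projects along the observers to a surface in $Z$. The three rays, in both spacetimes, project to countably many smooth curves. Choose $x_0$ with projection outside these curves. This gives a configuration.

Any other common point $\tilde q$ of the four rays would come after $q$, so it would lie on $\gamma_0$ strictly between $q$ and $x_0$. Follow $\gamma_1$ from $q$ to $\tilde q$, and then $\gamma_0$ to $x_0$. This path has a corner, so $x_0\in I^+(q)$, a contradiction. ∎

### Step 1. First intersections correspond

Let $\gamma_1,\gamma_2$ start at unrelated points $x_1,x_2\in U^+$ and first meet at $q\in D$. We claim that the corresponding rays in $M'$ meet, and that their first intersection $q'$ satisfies
$$q'\in D',\qquad\rho'(q',\cdot)=\rho(q,\cdot). \tag{13}$$

Take a regular $x\in E(q)$ whose direction $\theta_0$ differs from $\theta_1$ and $\theta_2$. On the circle through these three directions, choose a fourth direction $\theta_3$ close to $\theta_1$. Its geodesic passes close to $x_1$.

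Slide $x_1$ slightly along its geodesic if necessary, and choose $x_3\ne x_1$ on the new geodesic at the same value of $\mathbf t$. Then $x_1,x_2,x_3$ are mutually unrelated. The sliding does not change $\gamma_1\cap\gamma_2$ in either spacetime, because it takes place outside $J^+(x_2)$.

Lemma 9 gives a focusing configuration with $x_0$ near $x$. By (F), its four rays have a common point in $M'$. Hence $q'$ exists, lies in $D'$, and causally precedes $x_0$. The point $q'$ depends only on the original two rays, and the points $x_0$ are dense in $E(q)$. Thus $E(q)\subset J^+_{M'}(q')$, which says $\rho'(q',\cdot)\le\rho(q,\cdot)$.

Now interchange the spacetimes, keeping the same two initial rays. This gives the opposite inequality and proves (13).

### Step 2. The conformal structure

Let $q\in D$. Choose an observer that meets $U^+\cap I^-(q)$ and misses $q$. It leaves $J^-(q)$ before $t=1$, at a point joined to $q$ by an achronal null geodesic. Slide that point slightly toward $q$.

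We obtain an open set $\Theta$ of directions at $q$ whose past rays reach a small piece of a level set of $\mathbf t$ in $U^+$ strictly before their cut points. Different directions give unrelated starting points, and the corresponding future rays first meet at $q$.

Step 1 therefore applies to every $q\in D$, and likewise to every point of $D'$. Since $E(q)$ determines $q$, we get a bijection $\Psi:D\to D'$ with
$$\rho'(\Psi q,\cdot)=\rho(q,\cdot). \tag{14}$$

*The map $\Psi$ is the identity on $U\cap D$.* For $x$ in this set, $E'(\Psi x)=E(x)$ contains two short null geodesics issuing from $x$ in different directions. If $\Psi x\ne x$, a causal curve from $\Psi x$ to $x$ would make a corner with one of them, which is impossible.

*The map $\Psi$ is continuous.* If $q_n\to q$, the points $\Psi q_n$ lie in the compact subset $J^+(\overline{U^+})\cap J^-(\bar U)$ of $M'$. Every limit point has the same arrival times as $\Psi q$, so it equals $\Psi q$.

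*The map $\Psi$ is a conformal diffeomorphism.* Take an open set of $z$ that are regular for both $q$ and $\Psi q$. The covectors $d\rho'(\cdot,z)$ at $\Psi q$ fill an open set of null directions. So four of the functions $\rho'(\cdot,z)$ form coordinates, and (14) shows that $\Psi$ is smooth. The same holds for $\Psi^{-1}$. By (14), $d\Psi^*$ maps an open piece of the null cone to null covectors. A quadratic form vanishing on such a piece is a multiple of the inverse metric.

We may thus identify $D'$ with $D$ and write $\hat g'=e^{2\omega}\hat g$, where $\omega=0$ on $U\cap D$.

### Step 3. The conformal factor

Take a configuration focusing at $q\in D$, with gravitational beams having a common polarization $n$ at $q$ in $M$. In either spacetime, any common point of the rays lies in the identified region $D$, as do the segments joining it to the $x_j$. Hence the configuration also focuses at $q$ in $M'$.

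The eikonal equation is conformally invariant, so the phases have the same jets along these segments. The equation for $\alpha_j$ says $\operatorname{div}(\alpha_j^2\nabla S_j)=0$ on the ray, so
$$\alpha_j'=e^{-\omega}\alpha_j.$$
For a vector $N$ orthogonal to $k$, we have $\nabla'_kN=\nabla_kN+k(\omega)N+N(\omega)k$. The transported unit covectors therefore satisfy $n_j'\in e^\omega n+\mathbb R\xi_j$ at $q$. So Lemma 7(ii) applies in both spacetimes.

In (11), the four amplitudes change by $e^{-4\omega}$ in total, $\lambda$ changes by $e^{-2\omega}$, and the volume changes by $e^{4\omega}$. Consequently
$$\lim\mathcal I'=e^{-2\omega(q)}\lim\mathcal I .$$
These limits are equal and nonzero. Hence $\omega(q)=0$, and $\hat g'=\hat g$ on $D$.

### Step 4. The scalar fields

Fix $q\in D$ and put $p=d(\hat\phi-\hat\phi')(q)$. We show that $p=0$.

Take a configuration focusing at $q$. For $j=1,2,3$, use gravitational beams with $\alpha_j(q)=4$ and polarization $n$ at $q$. For $j=0$, use a scalar beam with $A_{0,0}(q)=(0,c)$, where $c\in\mathbb R^L$ is arbitrary.

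The metrics agree, so we can use the same phases and leading amplitudes in both spacetimes along the segments to $q$. Write $A_{j,0}=\alpha_j\mathbf a_j$ on $\gamma_j$, with $\mathbf a_j$ parallel. By (8), the next amplitudes differ at $q$ by
$$(b_j,d_j):=(A_{j,1}-A'_{j,1})(q)=\frac i2\alpha_j(q)\int_{x_j}^q(W-W')\mathbf a_j\,ds. \tag{15}$$
Here $\dot\gamma_j=\xi_j^\sharp$, and the integrand is parallel transported to $q$. For fixed $A_{j,0}(q)$, this expression is continuous in the ray and homogeneous of degree $-1$ in $\xi_j$.

Subtracting the two gauge conditions $\Gamma_1=0$ in (9) for the scalar beam gives
$$i\,\bar b_0(\xi_0,\cdot)=2\,c\cdot p. \tag{16}$$

In (12), the functions $\mathcal A_0$ and $\mathcal A_0'$ now coincide near $q$. Since $\tau(\mathcal I-\mathcal I')\to0$, the rescaling used for (11) gives $(\mathcal A_1-\mathcal A_1')(q)=0$.

We compute this difference. Each term of $\mathcal A_1$, including those arising in the construction of $u_{jk}$, loses one power of $\tau$ in one of three ways:

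1. A derivative falls on a factor other than the exponential.
2. One leading amplitude is replaced by $A_{j,1}$.
3. A one-derivative term of $\mathcal R$ is used.

Terms of the first kind agree in the two spacetimes. By (S), the difference of the remaining terms is exactly the coefficient of $\nu$ in the flat pairing $\mathbf r\cdot\mathbf a_0$, computed with background $(\eta,\nu\,p\cdot x)$ and amplitudes $A_{j,0}(q)+\nu(b_j,d_j)$.

The tensors $b_1,b_2,b_3$ contribute nothing. They change only the metric part of $\mathbf r$, at order $\nu$, while the metric part of the zeroth amplitude is already of order $\nu$. Lemma 7(i) therefore yields
$$b_0(n,n)=-\sum_{j=1}^3\frac{\lambda_j}{\lambda}\,c\cdot d_j. \tag{17}$$

Now fix a regular point of $E(q)$, with direction $\theta_0$ and covector $\xi_0$. This fixes $b_0$ through (15). Let $n\perp\xi_0$ be a unit covector whose circle of orthogonal null directions contains some $\theta_*\in\Theta\setminus\{\theta_0\}$. By Lemma 9 and continuity, (17) holds for all distinct $\theta_1,\theta_2,\theta_3$ near $\theta_*$ on this circle.

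Let these three directions tend to $\theta_*$. Represent the null directions in $n^\perp$ by $(1,\theta)$, with $\theta$ on the unit circle. The determinant of three such vectors is, up to sign, half the product of their three chord lengths. Cramer's rule applied to $\sum\xi_j=0$ gives
$$|\xi_1|=\mathrm{const}\cdot\frac{|\theta_0-\theta_2|\,|\theta_0-\theta_3|}{|\theta_1-\theta_2|\,|\theta_1-\theta_3|}\longrightarrow\infty,$$
and likewise for $\xi_2$ and $\xi_3$. By (15), $d_j\to0$. By (10) and (17), $b_0(n,n)=0$.

The admissible $n$ form a nonempty open set of unit covectors in $\xi_0^\perp$. So the quadratic form $b_0$ vanishes on all of $\xi_0^\perp$, and in particular $b_0(\xi_0,\xi_0)=0$. Then (16) gives $c\cdot p(\xi_0^\sharp)=0$. This holds for every $c$ and for an open set of null directions, so $p=0$.

Thus $\hat\phi-\hat\phi'$ is constant on the connected set $D$. It vanishes on $U^+$, so it vanishes on $D$. This proves Theorem 1. ∎
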